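# The Kudla–Millson lift in higher genus and the Chow ring of special cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an orthogonal modular variety of dimension $n$ whose lattice locally splits enough hyperbolic planes. We prove that the Kudla–Millson lift is injective in every genus $g\le (n+1)/3$, and that this range cannot be enlarged in general. We determine the Chow ring of special cycles in these codimensions and in roughly the top quarter of codimensions. In both ranges it injects into cohomology. It is one-dimensional in degree $n-2$ and zero above. For K3 surfaces of every degree, this proves the Oprea–Pandharipande conjecture for the ring generated by the full Noether–Lefschetz loci.

## 1. Introduction

Let $L$ be an even lattice of signature $(n,2)$. Put $V=L\otimes\mathbb Q$, $m=n+2$ and $k=m/2$. Let $K=\prod K_p\subset O(V)(\mathbb A_f)$ be the group preserving $\widehat L$ and acting trivially on $L'/L$. Let $X=\Gamma\backslash D$ be the modular variety of $\Gamma=\widetilde O^+(L)$, with Hodge class $\lambda$. Chow groups have complex coefficients, except in Corollary E.

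A tuple $x\in V^g$ with positive definite span defines a special subvariety $Z(x)$. For a $K$-invariant Schwartz function $\phi\in\mathcal S(V(\mathbb A_f)^g)$, Kudla's special cycles are
$$Z(T,\phi)=(-\lambda)^{g-\operatorname{rk}T}\sum_{x \bmod \Gamma,\ q(x)=T}\phi(x)Z(x)\in CH^g(X).$$
Let $R^g$ be their span. Then $R^*$ is a ring [YZZ]. By [LY], it suffices to use the functions $\phi_\mu=1_{\mu+\widehat L^g}$ with $\mu\in(L'/L)^g$.

Let $S_g(L)$ be the space of Siegel cusp forms of genus $g$ and weight $k$ for the Weil representation of $L$, with $S_0(L)=\mathbb C$. Write $U$ for the hyperbolic plane. We say that $L$ *splits $j$ planes locally* if $U^j$ is an orthogonal summand of $L\otimes\mathbb Z_p$ for every $p$.

### Previous results

Injectivity of the Kudla–Millson lift $S_g(L)\to H^{2g}(X)$ of [KM] was proved for $g=1$ by Bruinier [Br] and Bruinier–Funke [BF]. Kiefer–Zuffetti [KZ] proved it for $g=2$ when $L$ splits four planes locally. See [LZZ] and [Yao] for Hilbert and unitary analogues. Bruinier–Zuffetti [BZ1] deduced dimension formulas for $g\le2$. For $g<(n+2)/4$ they obtained bounds conditional on injectivity.

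For moduli spaces of lattice-polarized K3 surfaces, Oprea and Pandharipande conjectured that the tautological Chow ring is one-dimensional in degree $n-2$ and zero in degrees $n-1$ and $n$ [CK, Conjecture 1.1]. This ring is generated by Noether–Lefschetz loci [PY]. Van der Geer–Katsura [GK] treated the powers of $\lambda$, and Petersen [P] proved the vanishing in cohomology. In the Chow ring, the conjecture was proved for elliptic K3 surfaces [CK] and in degree two [COP], using explicit projective models.

### New results

**Theorem A.** *Suppose that $n\ge6$, that $3g\le n+1$, and that $L$ splits $g$ planes locally. Then the Kudla–Millson lift $S_g(L)\to H^{2g}(X)$ and the cycle class map $R^g\to H^{2g}(X)$ are injective, and*
$$\dim R^g=\sum_{r=0}^g\dim S_r(L).$$

For the unimodular lattice of signature $(26,2)$ this covers $g\le 9$, and the lift is not injective for $g=10$ (Remark 3.3).

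**Theorem B.** *Let $e\ge0$. Suppose that $n>4e+4$ and that $L$ splits $2e+1$ planes locally. If $e\le1$, then $R^{n-e}=0$. If $e\ge2$, then*
$$\lambda^{n-2e+2}\colon R^{e-2}\longrightarrow R^{n-e}$$
*is an isomorphism, and $R^{n-e}$ injects into cohomology.*

Zero-cycles need no local hypothesis.

**Theorem C.** *$R^n=0$ for every $L$ with $n\ge5$. Special zero-cycles also vanish on products of two open modular curves, at every level.*

**Corollary D.** *Let $X=\mathcal F_{2d}$ be the moduli space of quasi-polarized K3 surfaces of any degree $2d$. Then*
$$R^{19}=R^{18}=0,\qquad R^{17}=\mathbb C\lambda^{17}\neq0,\qquad \lambda^{15}\colon R^1\xrightarrow{\ \sim\ }R^{16},$$
*and Theorem A applies for $g\le6$. For every polarizing lattice of rank at most $6$, we have $\dim R^{n-2}=1$ and $R^{n-1}=R^n=0$.*

**Corollary E.** *Let $E_1,E_2$ be elliptic curves over $\mathbb Q$ with root number $-1$. Let $P_1,P_2$ be their Heegner points for one imaginary quadratic field satisfying the Heegner hypothesis for both. Then*
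$$z(P_1,P_2)=[P_1,P_2]-[P_1,0]-[0,P_2]+[0,0]$$
*is torsion in the integral Chow group $CH_0(E_1\times E_2)$.*

Corollary E is a case of Beilinson's conjecture on zero-cycles. See [GL] for earlier examples.

**Scope.** In $R^*$, a Noether–Lefschetz locus is taken with all its geometric components. Some authors also admit single components as tautological classes. Whether this enlarges the ring is an open question [LY], which we do not settle. Under that convention, Corollary D proves the conjecture for the subring $R^*$. We do not determine the middle degrees. Theorems A and B rely on Arthur's classification, while Theorem C does not.

**Method.** Theorem A uses the doubling method, as in [BF], with a test function that removes the bad Euler factors. Theorem B rests on a residue theorem on Siegel space (Section 4). Its vector field is an indefinite analogue of the theta series with which Freitag and Weissauer construct holomorphic differential forms. Detecting theta lifts from Arthur parameters is an idea of Bergeron–Millson–Moeglin. The signature obstruction in Sections 5 and 7 is the incoherence phenomenon of Kudla–Rallis.

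## 2. Results used

Let $G_r$ be $Sp_{2r}$ if $m$ is even, and its metaplectic cover if $m$ is odd. For a quadratic space $Q$, let $\omega_Q$ be the Weil representation on $\mathcal S(Q^r)$ and $\chi_Q$ the discriminant character.

A representation $\pi_v$ of $G_r$ *occurs in* $Q_v$ if it is a quotient of $\omega_{Q_v}$. Here $\dim Q_v\equiv m \pmod 2$. If a cuspidal representation has nonzero theta lift to $O(Q)$, then it occurs in $Q$ at every place.

Below, $\pi$ is an irreducible cuspidal representation of $G_r$, genuine if $m$ is odd, and $\Sigma$ is a large finite set of places. We twist the Satake parameters $c_p(\pi)$ by $\chi_V$. Thus $L^\Sigma(s,\pi)$ is the standard $L$-function governing lifts to spaces of character $\chi_V$.

**(T1) Modularity** [Bo, Z, BR]. Define $Z(T,\phi)$ for all $\phi$ by first averaging $\phi$ over $K$. For $g\le n$, the series
$$Z_g(\tau,\phi)=\sum_T Z(T,\phi)q^T$$
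is a holomorphic modular form of weight $k$. It depends $G_g(\mathbb A_f)$-equivariantly on $\phi$. The same holds for the Shimura variety of $SO(V)$ at any level.

**(T2) Arthur parameters** [A, Theorem 1.5.2], [GI, Theorem 1.1]. There are *blocks* $\tau_i[d_i]$, with $\tau_i$ self-dual unitary cuspidal on $GL_{n_i}$ and $\sum n_id_i\le 2r+1$, such that for $p\notin\Sigma$
$$c_p(\pi)=\bigcup_i c_p(\tau_i)\cdot\{p^{(d_i-1)/2},p^{(d_i-3)/2},\dots,p^{(1-d_i)/2}\}.$$
If $n_i=1$, then $d_i\equiv m+1 \pmod 2$. We put $d(\pi)=\max d_i$.

We also use three theorems of Jacquet and Shalika on a unitary cuspidal $\tau$. Its Satake parameters satisfy $p^{-1/2}<|\alpha|<p^{1/2}$. Its $L$-function has no zero on $\operatorname{Re}s\ge1$. It is not nearly equivalent to a proper isobaric sum.

**(T3) Poles** [KR, Theorem 7.2.5], [Y, §§9–10]. Let $\eta^2=1$, and suppose that $L^\Sigma(s,\pi\otimes\eta)$ has a pole at $(d+1)/2\ge1$. Then $\pi$ has nonzero theta lift to a rational quadratic space of dimension $2r+1-d$ and character $\chi_V\eta$.

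**(T4) Conservation** [SZ]. Suppose that $\pi_v$ occurs in two spaces with the same character, whose dimensions add up to less than $4r+4$. Then these spaces are Witt equivalent. This includes $v=\infty$.

**(T5) Unramified correspondence** [R1, K1]. Suppose that $p\notin\Sigma$ and $\pi_p$ occurs in $V_p$. If $r>k$, then $p^{r-k}\in c_p(\pi)$. Suppose that $r=k$, and that a map $\omega_{V_p}\to\pi_p$ is nonzero on the spherical vector and is a Hecke eigenvector for $SO(V_p)$ with parameter $c$. Then $c_p(\pi)=c\cup\{1\}$.

**(T6) Nonvanishing.** Let $V'$ be a rational space with $\chi_{V'}=\chi_V$ and dimension $m'>2r+1$. The theta lift of $\pi$ to $O(V')$ is nonzero if the following three conditions hold:

- every $\pi_p$ occurs in $V'_p$;
- some integral $\int_{G_r(\mathbb R)}\langle\omega_{V'}(h)\varphi,\varphi\rangle\overline{\langle\pi(h)f,f\rangle}\,dh$ converges absolutely and is nonzero;
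- $L^\Sigma(s,\pi)$ has no zero at $m'/2-r$.

This follows from the tower property [R2] and the Rallis inner product formula. See [GQT, §11] for $m'\le4r+2$ and [Li] for larger $m'$. If the Witt index is at least $2r$, the lift is always nonzero [R2].

**(T7) Coinvariants** [R2], [GQT, §5]. If $Q=U^N$ over $\mathbb Q_p$ and $N>2r$, then the space of $Sp_{2r}$-coinvariants of $\mathcal S(Q^r)$ is an irreducible $O(Q)$-module.

**Lemma 2.1.** *Put $d=d(\pi)$.*

1. *$L^\Sigma(s,\pi)$ has no real zero with $s\ge(d+1)/2$.*
2. *If $\eta[d]$ is a block with $\eta$ a character, then $\pi$ lifts nontrivially to a space $V''$ of dimension $2r+1-d\equiv m\pmod 2$ and character $\chi_V\eta$.*

*Proof.* For $s\ge (d+1)/2$, all the factors given by (T2) are evaluated at points $\ge1$, so none vanishes. This remains true after twisting by $\eta$. In case (2), the twist has the factor $\zeta^\Sigma(s-(d-1)/2)$, and (T3) applies. ∎

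## 3. Proof of Theorem A

The hypotheses imply $2g\le n-2$. The Baily–Borel boundary of $X$ has dimension at most one, and $\lambda$ is ample on the compactification. So two general sections of a multiple of $\lambda$ cut out a compact subvariety of $X$. Integration over it gives a map $\deg\colon H^{2n-4}(X)\to\mathbb C$, normalized by $\deg\lambda^{n-2}=1$.

For $\alpha\in R^r$ and $\beta\in R^{r'}$ with $r,r'\le g$, put
$$(\alpha,\beta)=\deg(\alpha\bar\beta\lambda^{n-2-r-r'}).$$
This depends only on cohomology classes. We will also prove that **this pairing is nondegenerate on $R^g$**. The case $g=0$ is clear, so let $g\ge1$.

On special cycles, $\deg$ computes volumes. The product formula for special cycles and the geometric Siegel–Weil formula ([K2, §4], [BZ2]) give
$$\big(Z_r(\tau,\phi),Z_{r'}(\tau',\phi')\big)=\pm E\big(\operatorname{diag}(\tau,-\bar\tau'),s_0,\phi\otimes\bar\phi'\big).\tag{3.1}$$
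Here $E$ is the Siegel Eisenstein series of weight $k$ and genus $r+r'$, and $s_0=k-(r+r'+1)/2$. Weil's convergence condition holds because $r+r'\le n-2$. The Shimura variety of level $K$ is connected because $L$ splits a plane locally. Since $E$ is $O(V)(\mathbb A_f)$-invariant in its Schwartz function, (3.1) holds for every $\phi'$ as long as $\phi$ is $K$-invariant.

**Lemma 3.1.** *Let $1\le r\le g$ and let $p$ be any prime. There are functions $\phi'_{\nu,p}\in\mathcal S(V_p^r)$ such that, for all $\mu,\nu$,*
$$\langle\omega(h)\phi_{\mu,p},\phi'_{\nu,p}\rangle=1_{G_r(\mathbb Z_p)}(h)\,\langle\omega(h)\phi_{\mu,p},\phi_{\nu,p}\rangle .$$

*Proof.* Write $L_p=U^r\oplus L_1$. The Weil representation of $U^r$ is the linear action on $\mathcal S(W^r)$, where $W=\mathbb Q_p^{2r}$. The corresponding tensor factor of every $\phi_{\nu,p}$ is $1_{\Lambda^r}$, where $\Lambda=\mathbb Z_p^{2r}$. We replace this factor by a function $\xi$ on $(p^{-1}\Lambda/\Lambda)^r$, extended by zero.

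If an $r$-tuple $w$ spans the subspace $I\subset p^{-1}\Lambda/\Lambda$, put $\xi(w)=\mathrm{Mob}(I)/N(I)$. Here $\mathrm{Mob}$ is the Möbius function of the lattice of subspaces, and $N(I)$ counts the $r$-tuples spanning $I$.

Let $I_h$ be the image of $h\Lambda\cap p^{-1}\Lambda$ in $p^{-1}\Lambda/\Lambda$. By the Cartan decomposition, $\dim I_h\le r$, and $I_h=0$ exactly when $h\Lambda=\Lambda$. Hence
$$\int_{(h\Lambda)^r}\xi=\operatorname{vol}(h\Lambda\cap\Lambda)^r\sum_{I\subset I_h}\mathrm{Mob}(I)=1_{G_r(\mathbb Z_p)}(h).\qquad∎$$

**Lemma 3.2.** *If $\pi$ is generated by a holomorphic cusp form of genus $r$ and $3r\le n+1$, then $L^\Sigma(s,\pi)$ has no zero at $k-r$.*

*Proof.* Otherwise Lemma 2.1(1) gives $d(\pi)\ge m-2r\ge r+1$. A block of this length is a character. So $\pi$ lifts to a space $V''$ with
$$\dim V''\le 4r+1-m\le r.$$
If $\dim V''=r$, then $m=3r+1$, contradicting $\dim V''\equiv m\pmod 2$. So $\dim V''<r$. Then $V''_p$ represents no nonsingular matrix of size $r$, and all nonsingular Fourier coefficients vanish on $\pi$. This is impossible for a holomorphic cusp form. ∎

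Let $\Sigma$ consist of $\infty$ and the primes dividing $2|L'/L|$. Define $\phi'_\nu$ by Lemma 3.1 at the primes of $\Sigma$, leaving the other factors of $\phi_\nu$ unchanged. For $f=(f_\mu)\in S_r(L)$, define two elements of $R^r$:
$$\vartheta_r(f)=\sum_\mu\langle Z_r(\cdot,\phi_\mu),f_\mu\rangle_{\rm Pet},\qquad \vartheta'_r(f)=\sum_\nu\langle Z_r(\cdot,\phi'_\nu),f_\nu\rangle_{\rm Pet}.$$
By [KM], the class of the Kudla–Millson lift of $f$ is that of $\overline{\vartheta_r(f)}$, up to sign.

We compute $(\vartheta_r(f),\vartheta'_{r'}(f'))$ by unfolding (3.1), as in [Ga, PSR, Li]. If $r\ne r'$, the result is zero. Indeed, every orbit has a stabilizer containing the unipotent radical of a proper parabolic subgroup of the larger group.

If $r=r'\ge1$, we obtain the doubling integral. Its local factors at $s_0$ are the continued integrals
$$\int\langle\omega(h)\phi_\mu,\phi'_\nu\rangle\overline{\langle hf_\mu,f'_\nu\rangle}\,dh.$$
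Decompose $S_r(L)$ orthogonally into Hecke eigenspaces outside $\Sigma$. Distinct eigenspaces pair to zero. On one eigenspace, the local factors are as follows.

- At $\infty$, the factor is the squared $L^2$-norm of a matrix coefficient of the holomorphic discrete series. It is finite and positive, since $k>r$.
- At $p\in\Sigma$, Lemma 3.1 restricts the integral to $G_r(\mathbb Z_p)$, where it is independent of $s$. This group fixes $\sum_\mu\phi_\mu\otimes\bar f_\mu$.
- The other primes give $L^\Sigma(k-r,f)$ divided by Dirichlet $L$-values in their region of absolute convergence.

So on each eigenspace the pairing is a nonzero constant times $L^\Sigma(k-r,f)\langle f',f\rangle$. By Lemma 3.2 it is nondegenerate.

It follows that the Kudla–Millson lift is injective. Pairing the classes $\lambda^{g-r}\vartheta_r(f)$ with the classes $\lambda^{g-r'}\vartheta'_{r'}(f')$ also shows that $(\ ,\ )$ has rank at least $\sum_{r\le g}\dim S_r(L)$ on $R^g$.

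Conversely, a functional $\ell$ on $R^r/\lambda R^{r-1}$ gives the cusp form $(\ell Z_r(\cdot,\phi_\mu))_\mu\in S_r(L)$, and this form determines $\ell$. Hence $\dim R^g\le\sum_{r\le g}\dim S_r(L)$. Equality follows, the pairing is nondegenerate, and $R^g$ injects into cohomology. ∎

**Remark 3.3.** Let $L$ be unimodular of signature $(26,2)$, so that $k=14$. Let $f$ be the genus 10 Ikeda lift of the elliptic cusp form $f_0$ of weight 18. By [I],
$$L(s,f)=\zeta(s)\prod_{i=1}^{10}L(s+14-i,f_0).$$
This vanishes at $s=k-10=4$, since $L(9,f_0)=0$. The Rallis inner product formula holds here in Weil's convergent range. All finite places are unramified, and the archimedean integral converges. So the Kudla–Millson lift of $f$ has norm zero.

## 4. A residue theorem

Assume $n\ge5$. By Meyer's theorem, $V=V_0\oplus U^2$ with $V_0$ positive definite. Let $g\le n$, and let $\ell$ be a functional on $R^g$. For $r\le g$ put
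$$F_r(\phi)=\ell\big((-\lambda)^{g-r}Z_r(\cdot,\phi)\big),\qquad F=F_g.$$
We regard these as functions on the adelic groups.

Suppose that $\ell$ kills $\lambda^{g-r+1}R^{r-1}$, where $R^i=0$ for $i<0$. Then every $F_r(\phi)$ is cuspidal. Moreover, the Fourier expansion of every $F(\phi)$ is supported on matrices of rank at least $r$.

**Proposition 4.1.** *Suppose also that $r<g$ and $b:=g+r+1-n\ge0$. Put $V'=V_0\oplus U^b$. If $r=0$, then $F_0=0$. If $r>0$, then every irreducible cuspidal representation generated by forms in the image of $F_r$ has zero theta lift to $O(V')$.*

*Proof.* Put $t=g-r$. The signature of $V'$ is $(a,b)$ with $a=g+r-1\ge2r$. Its dimension $m'$ satisfies $m+m'=2(g+r+1)$.

**Step 1: a divergence-free vector field.** In the Fock model of $\omega_{V'_\infty}$, we use only polynomials in the positive variables $z_1,\dots,z_g\in\mathbb C^a$. Such a polynomial $f$ corresponds to the Schwartz function $e^{-\Delta/8\pi}f$ times the Gaussian. The group $U(g)$ acts naturally, twisted by $\det^{(a-b)/2}=\det^{k-2}$. The standard generators $X_{ij}=X_{ji}$ of $\mathfrak p^+$ act by multiplication by $(z_i,z_j)$, up to a common constant.

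Choose a complex $a\times r$ matrix $c$ of rank $r$ with $c^{\mathsf T}c=0$. Put
$$v_i=(-1)^i\det(z_1,\dots,\widehat{z_i},\dots,z_g,c),\qquad\varphi_{ij}=v_iv_j.$$
By Cramer's rule, $\sum v_iz_i$ lies in the column span of $c$, so it is isotropic. This says that
$$\sum_{i,j}X_{ij}\varphi_{ij}=0.\tag{4.1}$$
Under $z\mapsto zA$ we have $v\mapsto\det(A)A^{-1}v$. Hence the tensor $\sum X_{ij}\otimes\varphi_{ij}$ has weight $k$.

Let $\operatorname{res}$ denote restriction of Schwartz functions to tuples whose first $t$ entries vanish. Put $z'=(z_{t+1},\dots,z_g)$ and $\varphi_c=\det(c^{\mathsf T}z')^2$. This is a pluriharmonic polynomial. We claim that
$$\operatorname{res}\varphi_{ii}=C\varphi_c\quad(i\le t),\tag{4.2}$$
with $C\neq0$ independent of $i$.

Indeed, $e^{-\Delta/8\pi}$ averages a polynomial over imaginary Gaussian shifts. For an $a\times 2r$ matrix $M$, the Gaussian average of $\det(\xi_1,\dots,\xi_{t-1},M)^2$ is a nonzero multiple of $\det(M^{\mathsf T}M)$, by Laplace expansion and Cauchy–Binet. For $M=(z',c)$, this determinant is $(-1)^r\varphi_c$. Being harmonic, it is unchanged by averaging in $z'$. This proves (4.2).

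Fix finite Schwartz functions $\phi$ for $V$ and $\phi'$ for $V'$. Let $\theta_{ij}$ be the theta series on $G_g(\mathbb A)$ of $\varphi_{ij}\otimes\phi'$. Holomorphy gives $X_{ij}\overline{F(\phi)}=0$. By (4.1) and integration by parts,
$$\int_{[Sp_{2g}]}\sum_{i,j}(X_{ij}u)\,\theta_{ij}\,\overline{F(\phi)}=0\tag{4.3}$$
for every compactly supported Lipschitz function $u$. Here $[G]=G(\mathbb Q)\backslash G(\mathbb A)$.

**Step 2: a cutoff and a bound.** Let $P$ be the parabolic subgroup with Levi factor $GL_t\times Sp_{2r}$. Let $\nu(h)$ be the idele norm of the determinant of the $GL_t$-part in the Iwasawa decomposition of $h$. Put
$$H(h)=\max_{\gamma\in P(\mathbb Q)\backslash Sp_{2g}(\mathbb Q)}\nu(\gamma h).$$
The numbers $\nu(\gamma h)^{-1}$ are the covolumes of the rational isotropic $t$-planes for the norm defined by $h$. So $H$ is locally a maximum of finitely many analytic functions. Outside a null set, the maximum is attained only once.

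On a Siegel set, write $y\asymp\operatorname{diag}(y_1,\dots,y_g)$ with $y_1\gg\dots\gg y_g\gg1$. Then $H\gg(y_1\cdots y_t)^{1/2}$, so $H$ is proper on $[Sp_{2g}]$. Also $\theta_{ij}\ll(\det y)^{m'/4}$.

If $r>0$, a positive semidefinite matrix of rank at least $r$ has a nonzero diagonal entry of index at most $t+1$. Therefore $F(\phi)\ll(\det y)^{m/4}e^{-\epsilon y_{t+1}}$ for some $\epsilon>0$. If $r=0$, the same bound holds without the exponential. In either case,
$$\theta_{ij}\overline{F(\phi)}\ll H^{g+r+1}.\tag{4.4}$$
In (4.3) we take $u=\psi(H/Y)$, where $\psi$ is smooth, equal to $1$ on $(0,1]$, and equal to $0$ on $[2,\infty)$.

**Step 3: the limit $Y\to\infty$.** Write (4.3) as an integral over the subset $\{\nu=H\}$ of $P(\mathbb Q)\backslash Sp_{2g}(\mathbb A)$. The integrand is supported where $Y\le\nu\le2Y$. In Iwasawa coordinates, the measure is $\nu^{-(g+r+1)}d\nu/\nu$ times a finite measure on the other coordinates. After rescaling $\nu$ by $Y$, the bound (4.4) permits bounded convergence.

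The integrand is $U(g)$-invariant, so we take the compact coordinate $\kappa$ in $Sp_{2g}(\widehat{\mathbb Z})$. At such points, $X_{ij}\log\nu$ is a fixed nonzero constant if $i=j\le t$, and is zero otherwise.

Fix all coordinates except $\nu$, and let $\nu\to\infty$. Nonzero lattice vectors in the standard isotropic $t$-plane have length $\gg\nu^{-1/t}$, and those outside it have length $\gg1$. By Minkowski's second theorem, every other $t$-plane has covolume $\gg\nu^{-(t-1)/t}$. Hence eventually $H=\nu$.

The function $\nu^{-m/2}F(\phi)$ tends to $F_r(\operatorname{res}\omega(\kappa)\phi)$, by its Fourier expansion. The function $\nu^{-m'/2}\theta_{ii}$ tends to the genus $r$ theta series of $\operatorname{res}\varphi_{ii}\otimes\operatorname{res}\omega(\kappa)\phi'$. Both limits carry a unitary character of the $GL_t$-coordinate. These characters cancel in the product, because $V$ and $V'$ are Witt equivalent.

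Put $Q=V'\oplus(-V)\cong U^{g+r+1}$. Define an $Sp_{2r}(\mathbb A_f)$-invariant functional on $\mathcal S(Q(\mathbb A_f)^r)$ by
$$\beta(\phi'_r\otimes\bar\phi_r)=\int_{[Sp_{2r}]}\theta(\varphi_c\otimes\phi'_r)\,\overline{F_r(\phi_r)}.$$
By (4.2), and since $\int\psi'=-1$, the limit of (4.3) is
$$\int_{Sp_{2g}(\widehat{\mathbb Z})}\beta(\operatorname{res}\omega_Q(\kappa)\Phi)\,d\kappa=0.\tag{4.5}$$
By linearity this holds for every $\Phi\in\mathcal S(Q(\mathbb A_f)^g)$.

**Step 4: $\beta=0$.** Let $\Lambda\subset Q(\mathbb A_f)$ be an even unimodular $\widehat{\mathbb Z}$-lattice. Then $1_{\Lambda^g}$ is fixed by $Sp_{2g}(\widehat{\mathbb Z})$, so (4.5) gives $\beta(1_{\Lambda^r})=0$.

At each $p$, the function $1_{\Lambda_p^r}$ is nonzero in the coinvariants. Indeed, evaluation at $0$ in the linear model is invariant and does not kill it. By (T7), its $O(Q_p)$-translates span the coinvariants. Hence $\beta=0$. For $r=0$ this says that $F_0=0$.

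**Step 5: the whole lift vanishes.** Let $r>0$ and let $\pi$ be as in the statement. The argument above applies to every $c$, and to every translate of the theta series under $O(V')(\mathbb A)$. So the theta lifts of the weight $k$ vectors of $\pi$, formed with the functions $\varphi_c\otimes\phi'_r$, vanish identically.

The $U(r)$-type $\det^k$ has minimal Fock degree in $\pi_\infty$. Its joint harmonics are the pluriharmonic polynomials of type $\det^2$ in the positive variables, and these are spanned by the $\varphi_c$. By Howe [H, §§3–4], the joint harmonics of a type of minimal degree generate the full local theta lift. Hence the global lift of $\pi$ is zero. ∎

## 5. Cusp forms arising in high codimension

Assume the hypotheses of Theorem B. Put $g=n-e$ and $\delta=2g+1-m$. The condition $n>4e+4$ says exactly that $2\delta>m$.

**Lemma 5.1.** *Let $Q=U^{g+e}\oplus B$ over $\mathbb Q_p$, where $B$ is binary with ramified character $\eta$. Put $j=2e+1$, and let $GL_j(\mathbb Z_p)$ act in the standard way on the first $j$ hyperbolic planes. Then no nonzero functional on $\mathcal S(Q^g)$ is invariant under $Sp_{2g}(\mathbb Q_p)\times GL_j(\mathbb Z_p)$.*

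*Proof.* Let $W=\mathbb Q_p^{2g}$. The mixed model consists of Schwartz functions $f$ on $\operatorname{Hom}(\mathbb Q_p^{g+e},W)$ with values in $\mathcal S(B^g)$. The action is
$$((h,A)f)(w)=\omega_B(h)f(h^{-1}wA).$$

Stratify by the rank of $w$. By Witt's theorem, the orbits in a stratum are the fibres of the continuous map sending $w$ to its kernel and Gram matrix, modulo $GL_j(\mathbb Z_p)$. We apply Bernstein's localization principle and Frobenius reciprocity [Be, §1]. It then suffices to show, for each $w$, that no nonzero functional on $\mathcal S(B^g)$ transforms under the stabilizer of $w$ by a positive character. Let $E$ be the image of $w$.

Suppose first that $E^\perp$ is not totally isotropic. Then the stabilizer contains the group $SL_2$ of a symplectic plane. This group has no invariant functional on $\mathcal S(B)$. Indeed, as $B$ is anisotropic, unipotent invariance forces a multiple of evaluation at $0$, on which the torus acts by $\eta|\cdot|$.

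Now suppose that $E^\perp$ is totally isotropic. Write $\dim E=g+t$, where $0\le t\le e$. The stabilizer contains the unipotent group $\operatorname{Sym}^2E^\perp$. So the functional factors through the restriction $\mathcal S(B^g)\to\mathcal S(B^t)$. Consider an element $h$ that preserves $E^\perp$, has unit determinant $u$ there, and acts trivially on $E/E^\perp$. It acts on $\mathcal S(B^t)$ by $\eta(u)$. Fix a unit $u$ with $\eta(u)=-1$. It suffices to find such an $h$, together with $A\in GL_j(\mathbb Z_p)$, satisfying $hw=wA$.

Let $\operatorname{pr}$ be the projection to the first $j$ coordinates. The space $C=\operatorname{pr}(\ker w)$ has dimension at most $e-t$. The space $C'=\mathbb Q_p^j\cap w^{-1}(E^\perp)$ has dimension at least $j-2t>e-t$. Choose $v\in C'\cap\mathbb Z_p^j$ whose reduction modulo $p$ lies outside that of $C\cap\mathbb Z_p^j$. There is then an integral linear form $v^*$ with $v^*(v)=1$ and $v^*(C)=0$. Put
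$$A=1+(u-1)\,v\otimes v^*.$$
The form $v^*\circ\operatorname{pr}$ kills $\ker w$, so it descends to $E$. The map $y\mapsto y+(u-1)v^*(y)w(v)$ is an isometry of $E$, because $w(v)\in E^\perp$. By Witt's theorem it extends to the required $h\in Sp(W)$. ∎

**Proposition 5.2.** *Let $1\le r\le g$. Let $\pi$ be an irreducible cuspidal representation of $G_r$ generated by a holomorphic form of weight $k$. Suppose that for every $p$ there is a nonzero $K_p$-invariant intertwining map $\omega_{V_p}\to\pi_p$. Then $r<g$ and $d(\pi)\le\delta$.*

*Proof.* Put $d=d(\pi)$. The Satake parameters from a block $\tau_i[d_i]$ have absolute value less than $p^{d_i/2}$. If $r=g$, then $p^{(\delta-1)/2}\in c_p(\pi)$ by (T5), which forces $d\ge\delta$. So in all cases we may assume $d\ge\delta$.

Call a block *long* if $d_i\ge\delta$. Since $2r+1\le\delta+m<3\delta$, the $n_i$ of the long blocks add up to at most two.

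*Every long block is a character.* Suppose that $\tau_i[d_i]$ is long with $n_i=2$. Then $r\ge d_i>k$. Every other block has length at most $2r+1-2d_i\le2r-m$, so it cannot supply the parameter $p^{r-k}$ required by (T5). Hence some $\alpha\in c_p(\tau_i)$ lies in $p^{\mathbb Z/2}$, which forces $\alpha=1$. This holds for all $p\notin\Sigma$. So $\tau_i$ is nearly equivalent to the sum of the trivial character and its central character, a contradiction.

*The case $r<g$.* Let $\eta[d]$ be a block of maximal length. By Lemma 2.1, $\pi$ lifts to a rational space $V''$ with character $\chi_V\eta$ and dimension $m''=2r+1-d$. As $m<2d$ and $d\le 2r+1$,
$$m+m''<2r+1+d<4r+4.\tag{5.1}$$

The representation $\pi_\infty$ is the irreducible module of lowest weight $k$. It occurs in the real space of signature $(m,0)$, through the Gaussian. It also occurs in signature $(m-2,0)$, through an $r\times r$ minor times the Gaussian, since $r\le m-2$. These two spaces have opposite characters, and the first has the character of $V_\infty$.

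By (T4) and (5.1), $V''_\infty$ is Witt equivalent to $(m,0)$ if $\eta$ is even, and to $(m-2,0)$ if $\eta$ is odd. In particular $m''\ge m-2$, that is,
$$d\le2r+3-m.$$
For $r<g$ this gives $d\le\delta$.

*The case $r=g$ cannot occur.* By parity, $d=\delta$ or $d=\delta+2$.

Suppose that $d=\delta$. By (T5), at each $p\notin\Sigma$ one of the at most two long characters takes the value $1$. Any two nontrivial quadratic characters are simultaneously $-1$ at infinitely many primes. So we may take $\eta=1$. By (T4), $V''$ is then Witt equivalent to $V$ at every prime. Thus $V''\oplus(-V)$ is split at every prime, and its signature is $m-(n-2)=4$. But Weil's reciprocity law requires this signature to be divisible by $8$.

Suppose that $d=\delta+2$. Then $m''=m-2$, so $\eta$ is odd. Choose a prime $p$ at which $\eta$ ramifies. The space $Q=V_p\oplus(-V''_p)$ has dimension $2(g+e)+2$ and character $\eta_p$. So it has the form in Lemma 5.1, with the first $2e+1$ planes taken from $L_p$. The maps from $\omega_{V_p}$ and $\omega_{V''_p}$ to $\pi_p$, followed by the inner product, give a nonzero functional on $\mathcal S(Q^g)$. It is invariant under $Sp_{2g}(\mathbb Q_p)\times K_p$. This contradicts Lemma 5.1. ∎

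## 6. Proof of Theorem B

Keep $g=n-e$. We first show that
$$R^g=\lambda^{g-e+2}R^{e-2}.$$
Suppose that a nonzero functional $\ell$ on $R^g$ kills the right side. Let $r\ge0$ be minimal with $\ell(\lambda^{g-r}R^r)\ne0$. Then $r\ge e-1$, so $b=g+r+1-n\ge0$. The map $F_r$ of Section 4 is nonzero and has cuspidal image.

Proposition 4.1 excludes $r=0$. So let $\pi$ be an irreducible cuspidal representation generated by forms in the image of $F_r$. As $F_r$ is $K$-invariant, Proposition 5.2 gives $r<g$ and $d(\pi)\le\delta$. By Proposition 4.1, the lift of $\pi$ to $V'=V_0\oplus U^b$ is zero. We contradict this by checking (T6). Note that $m'=2r+1+\delta>2r+1$.

- If $b\ge2$, then $V'=V\oplus U^{b-2}$. Since $\pi_p$ occurs in $V_p$, it occurs in $V'_p$. If $b\le1$, then $r=e-1+b$ and $m'=n-2+2b>4r+4$. So $V'_p$ has Witt index at least $2r$, and every representation occurs in it.
- At infinity, take $\varphi_c$ and a lowest weight vector of $\pi_\infty$. The vector $\varphi_c$ is the tensor product of a lowest weight vector of weight $a/2+2$ and a highest weight vector of weight $-b/2$. So in Cartan coordinates the integrand is a positive multiple of $\prod_i(\cosh t_i)^{-(g+r+3)}$. It is integrable because $g+r+3>2r$.
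- We have $m'/2-r=(\delta+1)/2$. By Lemma 2.1, $L^\Sigma(s,\pi)$ has no zero there.

This proves the vanishing for $e\le1$ and the surjectivity for $e\ge2$.

Finally, let $e\ge2$ and $\alpha\in R^{e-2}$. If $\lambda^{n-2e+2}\alpha$ is zero in cohomology, then $(\alpha,\beta)=0$ for all $\beta\in R^{e-2}$. Section 3 applies in codimension $e-2$ and gives $\alpha=0$. This proves both injectivity statements. ∎

## 7. Zero-cycles and the corollaries

**Proof of Theorem C.** First let $V=U^2$, and let $Sh$ be the Shimura variety of $SO(V)$ at any level. It is a finite quotient of a union of components of $Y\times Y$, where $Y$ is an open adelic modular curve. The unit $\Delta(\tau_1)\Delta(\tau_2)$ shows that $\lambda=0$.

The group $CH_0(Y\times Y)$ is a quotient of $CH_0(Y)\otimes CH_0(Y)$. The group $CH_0(Y)$ is a quotient of the group of complex points of the Jacobian, tensored with $\mathbb C$. Hence $CH_0(Sh)$ is a direct sum of eigenspaces for the unramified Hecke algebra. Their parameters are $c_p(\pi_1)\otimes c_p(\pi_2)$, with $\pi_1,\pi_2$ unitary cuspidal on $GL_2$.

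Suppose that some special zero-cycle is nonzero, and choose an eigenfunctional $\ell$ that does not kill it. By (T1), and since $\lambda=0$, the forms $\ell Z_2(\cdot,\phi)$ are cusp forms of weight two, not all zero. Let $\pi$ be an irreducible constituent of the representation they generate. By (T5),
$$L^\Sigma(s,\pi)=\zeta^\Sigma(s)L^\Sigma(s,\pi_1\times\pi_2).$$
The Rankin–Selberg factor has no zero at $s=1$, by Shahidi's theorem. By (T3), $\pi$ therefore lifts to a rational four-dimensional space with trivial character.

By (T4), this space is split at every prime, because $\pi_p$ occurs in $U^2$. It is also positive definite, because $\pi_\infty$ occurs in signature $(4,0)$. No such space exists. So all special zero-cycles on $Sh$ vanish.

Now let $n\ge5$. Special zero-cycles on the Shimura variety of $SO(V)$ are combinations of $SO(W)(\mathbb A_f)$-orbits of CM points. Here $W\subset V$ is a negative rational plane, taken with both orientations. The space $W^\perp$ is positive definite of dimension at least five, so it represents $-W$. Thus each such orbit is, up to a multiple, the pushforward of a special zero-cycle for $W\oplus(-W)\cong U^2$. It therefore vanishes. Restricting to the identity component gives $R^n=0$. ∎

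**Proof of Corollary D.** Let $\Lambda$ be a polarizing lattice of rank $\rho$, and let $L$ be its complement in the K3 lattice. Then $n=20-\rho$. Over $\mathbb Z_p$, the K3 lattice is $U^{11}$, and $\Lambda$ embeds primitively in $U^\rho$. Primitive embeddings into an even unimodular $\mathbb Z_p$-lattice are unique up to isometry. So $L$ splits $11-\rho$ planes locally.

For $\rho\le6$, Theorem B applies with $e\le2$. For $\rho=1$ it applies with $e\le3$, and Theorem A applies with $g\le6$. ∎

**Proof of Corollary E.** Let $\varpi_i\colon X_0(N_i)\to E_i$ be the modular parametrizations. The symbol $z$ is bilinear, and cusps map to torsion points by Manin–Drinfeld. So $(x,y)\mapsto z(\varpi_1x,\varpi_2y)$ defines a map
$$CH_0(Y_0(N_1)\times Y_0(N_2))_{\mathbb Q}\to CH_0(E_1\times E_2)_{\mathbb Q}.$$

Let $x,y$ be Heegner points. The sum of their simultaneous class group translates $\sum_{\mathfrak a}(x_{\mathfrak a},y_{\mathfrak a})$, plus its complex conjugate, is a multiple of an $SO(W)(\mathbb A_f)$-orbit. It vanishes by Theorem C. Summing over the translates of $y$ shows that $z(P_1,P_2)+z(\bar P_1,\bar P_2)$ is torsion. Since the root numbers are $-1$, each $\bar P_i-P_i$ is torsion. Hence so is $z(P_1,P_2)$. ∎
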